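\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\hh}{\mathfrak{h}^3}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}

\begin{document}

\title{The weighted Weyl law on $GL(3)$ without Kloosterman sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Blomer's weighted local Weyl law for $SL_3(\ZZ)$, valid for
windows of any fixed size. It needs no Kloosterman sums, no Fourier coefficients of
Eisenstein series and no lower bounds for $L$-functions. A lattice point count then
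yields his density theorem and stronger forms of his large sieve and second moment
bounds.
\end{abstract}

\maketitle

\section{Introduction}

The Kuznetsov formula computes the inner product of two Poincar\'e series, once
spectrally and once in terms of Kloosterman sums. Sometimes the second computation is
unnecessary. For $SL_2(\ZZ)$, the strip $y>1$ embeds into the modular surface, so
Poincar\'e series supported there are exactly orthogonal. The same happens on $GL(3)$.
We show that this orthogonality is enough to count cusp forms in a bounded window.

Let $\BB$ be an orthogonal basis of Hecke--Maa{\ss} cusp forms $\phi$ for
$\Gamma=SL_3(\ZZ)$, with Fourier coefficients $A_\phi(m_1,m_2)$ normalized by
$A_\phi(1,1)=1$. Put
\[
 L(\phi\times\tilde\phi,s)=\zeta(3s)\sum_{m_1,m_2\geq1}
 \frac{|A_\phi(m_1,m_2)|^2}{(m_1^2m_2)^s},\qquad
 \omega_\phi=\underset{s=1}{\rm res}\,L(\phi\times\tilde\phi,s).
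\]
The spectral parameters $\nu_1,\nu_2$ and the Langlands parameter $\alpha$ of $\phi$
are related by
\[
 \alpha=(\alpha_1,\alpha_2,\alpha_3)=(2\nu_1+\nu_2,\ \nu_2-\nu_1,\ -\nu_1-2\nu_2).
\]
We order the $\alpha_j$ by decreasing imaginary part and write
$\|\alpha\|=\max_j|\alpha_j|$. The letter $\tau$ always denotes a purely imaginary
triple with sum zero, ordered in the same way, and
\[
 V=V(\tau)=\prod_{j<k}(1+|\tau_j-\tau_k|).
\]

Weyl's law for $\Gamma$ is due to Miller \cite{Mi}; see also Lapid and M\"uller
\cite{LM}. Blomer \cite[Theorem 1]{Bl} proved the following local version for one
sufficiently large absolute constant $K$. A related upper bound is due to Xiaoqing Li
\cite{Li}.

\begin{theorem}\label{thm1}
For every $K>0$ there are $c_1,c_2,T_0>0$, depending only on $K$, such that for all
$T_1,T_2\geq T_0$
\[
 c_1T_1T_2(T_1+T_2)\leq
 \sum_{\substack{\phi\in\BB\\ |\nu_1-iT_1|\leq K,\ |\nu_2-iT_2|\leq K}}
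 \frac1{\omega_\phi}\leq c_2T_1T_2(T_1+T_2).
\]
\end{theorem}

The proofs of such weighted counts that we know of \cite{Bl,GK,But2} go through a
Kuznetsov formula. The one in \cite{Bl} uses the Fourier expansion of Poincar\'e series
\cite{BFG}, bounds for four- and five-fold oscillatory integrals, and an analysis of
Whittaker transforms that includes the walls and the complementary series. For the
continuous spectrum it also uses the Fourier coefficients of Eisenstein series, Weyl's
law on $GL(2)$, and lower bounds for $L$-functions on the line $\Re s=1$.

Our proof needs none of these. We take one Poincar\'e series $P$ of norm one, supported
high in the cusp, and argue in three steps.
\begin{itemize}
\item $P$ is an approximate eigenfunction of the invariant differential operators. By
Chebyshev's inequality, most of its spectral mass lies in a small ball around $\tau$.
\item A cubic polynomial in the Hecke operators at $2$ nearly annihilates the
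non-cuspidal spectrum in this ball, but does not decrease the norm of $P$. So a fixed
proportion of the mass is cuspidal.
\item A cusp form in the ball carries mass $O(1/(V\omega_\phi))$, and this is sharp near
the centre. Only the leading term of the power series of the Whittaker function is
needed here.
\end{itemize}
The test function is that of \cite{Bl}, with its support moved and lengthened. The
second step adapts an idea of Lindenstrauss and Venkatesh \cite{LV}. They removed the
Eisenstein series from the unweighted Weyl law by a relation between the spectra at
different places, and tested the resulting operator on functions high in the cusp. The
first step allows us to replace their wave operator by constants.

The other three theorems in the introduction of \cite{Bl} can also be proved without
Kloosterman sums. By unitarity and \cite{LRS}, either $\alpha$ is purely imaginary, or
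$\phi$ is \emph{exceptional} and $\alpha$ is a permutation of
\begin{equation}\label{exc}
 (\rho+i\kappa,\ -\rho+i\kappa,\ -2i\kappa),\qquad \kappa\in\RR,\quad 0<\rho\leq2/5.
\end{equation}
The following density theorem is \cite[Theorem 2]{Bl}.

\begin{theorem}\label{thm2}
For $T\geq1$ and $\eps>0$,
\[
 \sum_{\substack{\phi\ {\rm exceptional}\\ |\kappa|=T+O(1)}}T^{4\rho}\ll_\eps T^{2+\eps}.
\]
\end{theorem}

We prove the large sieve on each unit ball separately.

\begin{theorem}\label{thm3}
For all $\tau$, all $N\geq1$ and all complex numbers $a(m_1,m_2)$,
\begin{equation}\label{local}
 \sum_{\|\alpha-\tau\|\leq1}\frac1{\omega_\phi}
 \Bigl|\sum_{m_1^2m_2\leq N}a(m_1,m_2)A_\phi(m_1,m_2)\Bigr|^2
 \ll\bigl(V+N+(VN)^{2/3}\bigr)\|a\|_2^2.
\end{equation}
Consequently, for $T_1,T_2\geq1$ and $\eps>0$,
\begin{equation}\label{global}
 \sum_{\substack{T_1\leq|\nu_1|\leq2T_1\\ T_2\leq|\nu_2|\leq2T_2}}
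 \Bigl|\sum_{n\leq N}a(n)A_\phi(n,1)\Bigr|^2
 \ll_\eps\bigl(T_1^2T_2^2(T_1+T_2)+T_1T_2N^2\bigr)^{1+\eps}\|a\|_2^2.
\end{equation}
\end{theorem}

The bound \eqref{global} is \cite[Theorem 3]{Bl}. For $m_1=1$ and a ball in generic
position at height $T$, where $V\asymp T^3$, the earlier results in the shape of
\eqref{local} have the factors $(T^3+T^2N)^{1+\eps}$ (Blomer and Buttcane \cite{BB}, who
include the Eisenstein series) and $(T^5+N+T^2N^{2/3})^{1+\eps}$ (Young \cite{Yo}). For
cusp forms, \eqref{local} improves both. It does not contain the bound
$(T^5+T^2N)^{1+\eps}$ of \cite{BB} for the long family.

\begin{theorem}\label{thm4}
For $T\geq1$, $\|\tau\|\leq T$ and $\eps>0$,
\[
 \sum_{\|\alpha-\tau\|\leq1}|L(\phi,1/2)|^2\ll_\eps T^{3+\eps}.
 \qquad\text{In particular,}\quad
 \sum_{T\leq|\nu_1|,|\nu_2|\leq2T}|L(\phi,1/2)|^2\ll_\eps T^{5+\eps}.
\]
\end{theorem}

The second bound is \cite[Theorem 4]{Bl}. For Theorems \ref{thm2}--\ref{thm4} we apply
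Parseval's identity to a linear combination of cusp forms, and count how often the domain
of integration covers the quotient. For a single form on $GL(2)$ this is a classical
argument \cite[Theorem 3.2]{Iw}. It is a geometric counterpart of the use of
Rankin--Selberg $L$-functions in \cite{DK,Yo,LP}. In particular, Lichtman and Pascadi
\cite{LP}, following \cite{LRS}, detect exceptional forms by the same pole of the
archimedean factor as we do.

We do not reprove the Kuznetsov formula itself, nor the asymptotic formula in the
appendix of \cite{Bl}. A reader interested only in Theorem \ref{thm1} can skip
Proposition \ref{propG} and Section \ref{seclat}.

\section{Whittaker functions}

We write the points of $\hh=GL_3(\RR)/O_3\RR^\times$ as
\[
 z=\begin{pmatrix}1&x_2&x_3\\&1&x_1\\&&1\end{pmatrix}
 \begin{pmatrix}y_1y_2&&\\&y_1&\\&&1\end{pmatrix},\qquad
 \det z=\det y=y_1^2y_2,\qquad d^*y=\frac{dy_1\,dy_2}{(y_1y_2)^3}.
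\]
Inner products are taken with respect to $dz=dx\,d^*y$ on $\Gamma\backslash\hh$ and
$d^*y$ on $(0,\infty)^2$. The Whittaker function, normalized as in \cite{Bl} up to a
constant, is
\begin{equation}\label{mellin}
 W_\alpha(y)=\frac{y_1y_2}{4\,n(\alpha)}\int_{(2)}\int_{(2)}
 \frac{\prod_j\Gamma(\frac{s_1+\alpha_j}2)\Gamma(\frac{s_2-\alpha_j}2)}
 {\Gamma(\frac{s_1+s_2}2)(\pi y_1)^{s_1}(\pi y_2)^{s_2}}\frac{ds_1\,ds_2}{(2\pi i)^2},
\end{equation}
where $n(\alpha)=\prod_{j<k}|\Gamma(\frac12+\frac i2\Im(\alpha_j-\alpha_k))|$. We quote
three classical identities.

\emph{The power series} (\cite{Bu,Ha}; for this form see \cite[Theorem 2]{But1}). If the
$\alpha_j$ are imaginary and distinct, the residues of \eqref{mellin} give
\begin{equation}\label{series}
 W_\alpha(y)=y_1y_2\sum_{\sigma\in S_3}c(\sigma\alpha)\,
 (\pi y_1)^{\alpha_{\sigma(1)}}(\pi y_2)^{-\alpha_{\sigma(3)}}\,S_{\sigma\alpha}(y).
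\end{equation}
Here $\sigma\alpha=(\alpha_{\sigma(j)})_j$, and with $a=(\alpha_1-\alpha_2)/2$,
$b=(\alpha_2-\alpha_3)/2$ we have
\begin{align*}
 c(\alpha)&=\Gamma(-a)\Gamma(-b)\Gamma(-a-b)/n(\alpha),\\
 S_\alpha(y)&=\sum_{m,n\geq0}\frac{(1+a+b)_{m+n}}{(1+a+b)_m(1+a+b)_n}\cdot
 \frac{(\pi y_1)^{2m}(\pi y_2)^{2n}}{m!\,n!\,(1+a)_m(1+b)_n}.
\end{align*}

\emph{The differential operators.} Let $\chi_\alpha(u)=\prod_j(u-\alpha_j)$, and let
$D(u)$ be the invariant differential operator with eigenvalue $\chi_\alpha(u)$ on
$y_1^{1+\alpha_1}y_2^{1-\alpha_3}$ for all $\alpha$. In terms of the generators in
\cite[(6.1.1)]{Go} it is $u^3-(\Delta_1+1)u+\Delta_2$. On a function
$e(x_1+x_2)y_1y_2\,g(y)$, it acts by applying to $g$ the operator
\begin{equation}\label{toda}
 (u-p_1)(u-p_2)(u-p_3)+4\pi^2y_1^2(u-p_3)+4\pi^2y_2^2(u-p_1),
\end{equation}
where $p_1=y_1\partial_{y_1}$, $p_3=-y_2\partial_{y_2}$ and $p_2=-p_1-p_3$.

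\emph{Stade's formula} (\cite{St}; for the normalization see \cite{But1}). For
$\Re s>\|\Re\alpha\|+\|\Re\beta\|$,
\begin{equation}\label{stade}
 Z_{\alpha,\beta}(s):=\int W_\alpha(y)\overline{W_\beta(y)}(\det y)^s\,d^*y
 =\frac{\prod_{j,k}\Gamma\bigl(\frac12(s-\alpha_j-\overline{\beta_k})\bigr)}
 {4\pi^{3s}\,\Gamma(\frac32s)\,n(\alpha)n(\beta)},
\end{equation}
and the integral converges absolutely.

We call a parameter \emph{admissible} if it is purely imaginary or a permutation of
\eqref{exc}.

\begin{lemma}\label{lemZ}
Let $\alpha,\beta$ be admissible and within distance $1$ of $\tau$. Then
$|Z_{\alpha,\beta}(s)|\asymp_sV^{s-1}$ for real $s>4/5$.
\end{lemma}

\begin{proof}
By Stirling's formula, the factor with index $(j,k)$ in \eqref{stade} has size
\[
 (1+|\tau_j-\tau_k|)^{(s-1-\Re\alpha_j-\Re\beta_k)/2}\,e^{-\pi|\tau_j-\tau_k|/4}.
\]
The exponentials cancel against $n(\alpha)n(\beta)$. Non-zero real parts occur as a pair
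$\pm\rho$, at two indices whose $\tau$-coordinates differ by at most $2$. So they also
cancel, up to a bounded factor.
\end{proof}

\section{Integrals over Whittaker functions}

Fix a smooth function $w\geq0$ with compact support in $(1,2)$ and $\int w^2=1$. For
$T_1,T_2\geq1$ and $X\geq3$ put
\begin{equation}\label{defF}
\begin{gathered}
 \tau=i(2T_1+T_2,\ T_2-T_1,\ -T_1-2T_2),\\
 f(y)=\frac1X\,w\Bigl(\frac{\log y_1}X\Bigr)w\Bigl(\frac{\log y_2}X\Bigr),\qquad
 F(y)=y_1^{1+\tau_1}y_2^{1-\tau_3}f(y).
\end{gathered}
\end{equation}
Then $V\asymp T_1T_2(T_1+T_2)$, $\|F\|=1$, and $F$ is supported in $(8,\infty)^2$. In
connection with \eqref{defF}, the symbol $o(1)$ refers to $\min(T_1,T_2)\to\infty$ with
$X$ fixed. No relation between $T_1$ and $T_2$ is assumed.

\begin{prop}\label{propF}
Let $T_1,T_2$ be sufficiently large in terms of $X$, and let $\alpha$ be purely
imaginary. Then $|\langle W_\alpha,F\rangle|^2\ll_XV^{-1}$ if $\|\alpha-\tau\|\leq1$, and
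$|\langle W_\alpha,F\rangle|^2\gg_XV^{-1}$ if $\|\alpha-\tau\|\leq1/(2X)$.
\end{prop}

\begin{proof}
For imaginary $a,b$ we have $|(1+a)_m|\geq|a|^m$ and
\[
 \Bigl|\frac{(1+a+b)_{m+n}}{(1+a+b)_m(1+a+b)_n}\Bigr|
 =\prod_{k=1}^n\Bigl|1+\frac m{k+a+b}\Bigr|\leq\binom{m+n}n\leq2^{m+n}.
\]
Hence $|S_\alpha(y)-1|\leq\exp(2\pi^2y_1^2/|a|+2\pi^2y_2^2/|b|)-1$. So all six series in
\eqref{series} are $1+o(1)$ on the support of $f$. The identity
$|\Gamma(it)/\Gamma(\frac12+it)|^2=\coth(\pi t)/t$ shows that $|c(\sigma\alpha)|$ is
independent of $\sigma$ and $\asymp V^{-1/2}$.

Put $\hat w(s)=\int w(t)e^{st}dt$. Apart from a factor of modulus $|c(\alpha)|$, the term
$\sigma$ contributes
\[
 X\,\hat w\bigl(X(\alpha_{\sigma(1)}-\tau_1)\bigr)\,
 \hat w\bigl(X(\tau_3-\alpha_{\sigma(3)})\bigr)+o(1)
\]
to $\langle W_\alpha,F\rangle$. For $\sigma\neq{\rm id}$ one of the two arguments tends
to infinity along $i\RR$, so this is $o(1)$. The term $\sigma={\rm id}$ gives both
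claims, because $\hat w$ is bounded on $i\RR$ and
$\Re\hat w(it)\geq\hat w(0)\cos1$ for $|t|\leq1/2$.
\end{proof}

For Theorems \ref{thm2}--\ref{thm4} we use truncated Whittaker functions as test
functions. The truncation in (a) is controlled as in \cite[Lemma 2]{Bl}, by applying
Stade's formula at a second point.

\begin{prop}\label{propG}
{\rm(a)} There is an absolute constant $\eta>0$ such that, for every $\tau$, the function
$G=W_\tau\cdot\det\cdot\mathbf 1_{\det\geq\eta V}$ satisfies $\|G\|^2\ll V$, and
$|\langle W_\alpha,G\rangle|\asymp1$ for all admissible $\alpha$ with
$\|\alpha-\tau\|\leq1$.

{\rm(b)} Let $0<\eps\leq1/4$, and let $T$ be sufficiently large in terms of $\eps$. Put
$\beta=(\frac14+iT,-\frac14+iT,-2iT)$ and $G'=W_\beta\cdot\mathbf 1_{\det\geq1}$. If
$\alpha$ is given by \eqref{exc} with $\rho\geq\eps$ and $|\kappa-T|\leq1/2$, then
$|\langle W_\alpha,G'\rangle|\asymp_\eps T^{2\rho-3/2}$. In particular
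$\|G'\|^2\asymp T^{-1}$.
\end{prop}

\begin{proof}
(a) By Lemma \ref{lemZ} we have $\|G\|^2\leq Z_{\tau,\tau}(2)\ll V$ and
$|Z_{\alpha,\tau}(1)|\asymp1$. By Cauchy--Schwarz,
\[
 |Z_{\alpha,\tau}(1)-\langle W_\alpha,G\rangle|
 \leq(\eta V)^{1/10}Z_{\alpha,\alpha}(9/10)^{1/2}Z_{\tau,\tau}(9/10)^{1/2}\ll\eta^{1/10}.
\]
It remains to take $\eta$ small.

(b) Mellin inversion gives
$\langle W_\alpha,G'\rangle=\frac1{2\pi i}\int_{(2)}Z_{\alpha,\beta}(s)\,ds/s$. With
$d=\kappa-T$, the numerator of \eqref{stade} is
\[
 \Gamma\Bigl(\frac{s+2id}2\Bigr)
 \prod_{\pm,\pm}\Gamma\Bigl(\frac{s\pm\rho\pm\frac14-id}2\Bigr)
 \prod_\pm\Gamma\Bigl(\frac{s\pm\rho-i(3T+d)}2\Bigr)
 \Gamma\Bigl(\frac{s\pm\frac14+i(3T+2d)}2\Bigr),
\]
and $n(\alpha)n(\beta)\asymp e^{-3\pi T}$. There is a simple pole at
$s_0=\rho+\frac14+id$. All other poles have real part at most
$\max(\rho,\frac14)\leq\Re s_0-\eps$. We move the contour to $\Re s=\Re s_0-\eps/2$. By
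Stirling's formula the residue has size $\asymp_\eps T^{2\Re s_0-2}$, and on the new line
\[
 Z_{\alpha,\beta}(s)\ll_\eps T^{2\Re s-2}(1+|s|)^{O(1)}e^{-\pi|\Im s|/2}.
\]
So the remaining integral is smaller than the residue by a factor $O_\eps(T^{-\eps})$.
The last claim is the case $\alpha=\beta$.
\end{proof}

\section{Maass forms}

Let $U\subseteq\Gamma$ be the group of upper triangular unipotent matrices, and let
$Q\subseteq\Gamma$ be the group of matrices with last row $(0,0,\pm1)$. Let $J$ be
antidiagonal with entries $1,-1,1$. The involution $\iota(z)=J\,{}^tz^{-1}J$ preserves
$\Gamma$, $U$ and $dz$, and interchanges $(x_1,y_1)$ with $(x_2,y_2)$. It takes $\phi$ to
the dual form $\tilde\phi$, which has parameter $(-\alpha_3,-\alpha_2,-\alpha_1)$ and the
same Rankin--Selberg $L$-function.

For a finite linear combination $\Phi$ of cusp forms and $m=(m_1,m_2)$ put
\[
 \Phi_m(y)=\int_{[0,1]^3}\Phi(z)e(-m_1x_1-m_2x_2)\,dx.
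\]
This is even in $m_2$ and vanishes if $m_1m_2=0$. For $\phi\in\BB$ and $m\in\NN^2$ we
have $\phi_m(y)=A_\phi(m)W_\alpha(m_1y_1,m_2y_2)/(m_1m_2)$; see \cite[Chapter 6]{Go}.

Let $g\geq0$ be a $Q$-invariant function that depends only on $x_2$ and $y$. The
Rankin--Selberg unfolding (cf.\ \cite[\S7.4]{Go}) reads
\begin{equation}\label{unfold}
 \int_{\Gamma\backslash\hh}|\Phi(z)|^2\sum_{\gamma\in Q\backslash\Gamma}g(\gamma z)\,dz
 =\frac12\sum_{m_1\geq1}\int\!\!\int_0^1
 \Bigl|\sum_{m_2\neq0}\Phi_m(y)e(m_2x_2)\Bigr|^2g\,dx_2\,d^*y.
\end{equation}
Indeed, unfold to $Q\backslash\hh$, where $Q\cong GL_2(\ZZ)\ltimes\ZZ^2$, and apply
Parseval's identity in $(x_3,x_1)$. The $GL_2(\ZZ)$-orbits of non-zero frequencies are
represented by $(0,m_1)$ with $m_1\geq1$, and each stabilizer contains the integral
translations in $x_2$ with index two. A second unfolding gives \eqref{unfold}.

If $g$ depends only on $\det z$, the right-hand side is
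$\sum_{m\in\NN^2}\int|\Phi_m|^2g\,d^*y$. For
$E(z,s)=\sum_{Q\backslash\Gamma}\det(\gamma z)^s$ and $s>1$ we obtain
\begin{equation}\label{RS}
 \int_{\Gamma\backslash\hh}|\phi(z)|^2E(z,s)\,dz
 =\frac{L(\phi\times\tilde\phi,s)}{\zeta(3s)}\,Z_{\alpha,\alpha}(s).
\end{equation}
The residue of $E(z,s)$ at $s=1$ is a positive constant. Hence Lemma \ref{lemZ} gives the
familiar relation
\begin{equation}\label{norm}
 \|\phi\|^2\asymp\omega_\phi.
\end{equation}

To remove the weights in Theorems \ref{thm2}--\ref{thm4} we use, as \cite{Bl} does, the
bound of Xiannan Li \cite[Theorem 2]{XLi}:
\begin{equation}\label{li}
 \omega_\phi\ll_\eps(1+\|\alpha\|)^\eps.
\end{equation}

\section{Eisenstein series}

Let $\mathcal M$ be the set of integral $3\times3$ matrices of determinant $2$, and let
$\TT\Phi(z)=\frac12\sum_{M\in\Gamma\backslash\mathcal M}\Phi(Mz)$ be the corresponding
Hecke operator. Its norm is at most $7/2$, and its adjoint is $\TT^*=\iota\TT\iota$.
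Write $z_j=x_j+iy_j$. On functions $\FF(z_1,z_2)$ of period one in $x_1$ and $x_2$, the
seven upper triangular representatives of $\Gamma\backslash\mathcal M$ act by
\begin{equation}\label{seed}
 \TT\FF(z_1,z_2)=\frac12\FF(z_1,2z_2)
 +\frac12\sum_{b=0}^1\FF\Bigl(2z_1,\frac{z_2+b}2\Bigr)
 +\sum_{b=0}^1\FF\Bigl(\frac{z_1+b}2,z_2\Bigr).
\end{equation}
The operator $\TT$ commutes with summation over $U\backslash\Gamma$, since both orders
give $\frac12\sum_{M\in U\backslash\mathcal M}\FF(Mz)$.

By Langlands' spectral decomposition \cite[\S10.13]{Go}, $L^2(\Gamma\backslash\hh)$ is a
direct integral of joint eigenfunctions $\varpi$ of $D(u)$, $\TT$ and $\TT^*$. They are
the cusp forms, the unitary Eisenstein series, and the constant function. We need only
the following consequence. For $P\in C_c^\infty(\Gamma\backslash\hh)$ of norm one, there
is a probability measure $\mu$ on the set of these $\varpi$ with
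\begin{equation}\label{spec}
 \mu(\{\phi\})=\frac{|\langle\phi,P\rangle|^2}{\|\phi\|^2}\quad(\phi\in\BB),\qquad
 \|\mathcal AP\|^2=\int|\mathcal A_\varpi|^2\,d\mu(\varpi).
\end{equation}
Here $\mathcal A$ is any polynomial in the above operators, and $\mathcal A_\varpi$ is
its eigenvalue on $\varpi$. Put
\[
 H(\xi)=1-\xi\TT+\xi^2\TT^*-\xi^3.
\]
The next lemma is the relation of \cite{LV} in the case at hand.

\begin{lemma}\label{lemE}
If $\varpi$ is not cuspidal and has parameter $\alpha$, then $H_\varpi(2^{\alpha_j})=0$
for some $j$.
\end{lemma}

\begin{proof}
The constant function has $\alpha=(1,0,-1)$ and $H_\varpi(1)=0$. Every unitary Eisenstein
series arises, by summation and analytic continuation, from a function
$y_1^{1+2s}y_2^{1/2+s}\psi(z_2)$ with $s\in i\RR$, and has the same eigenvalues as this
function (cf.\ \cite[Chapter 10]{Go}). Here $\psi$ is $y_2^{1/2+it}$ with $t$ real, a
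Hecke--Maa{\ss} cusp form for $GL_2(\ZZ)$, or a constant. In each case the normalized
Hecke eigenvalue $\lambda$ of $\psi$ at $2$ is real.

The exponent of $y_1$ shows that $2s$ is one of the $\alpha_j$. By \eqref{seed} we have
$\TT_\varpi=2^{-2s}+2^s\lambda$, and $\TT^*_\varpi$ is the complex conjugate of this
number. Therefore
\[
 H_\varpi(\xi)=(1-2^{-2s}\xi)(1-2^s\lambda\xi+2^{2s}\xi^2).\qedhere
\]
\end{proof}

\section{Poincar\'e series}

For $F\in C_c^\infty((0,\infty)^2)$ and $m\in\NN^2$ let
\[
 P_m(z)=\sum_{\gamma\in U\backslash\Gamma}\FF_m(\gamma z),\qquad
 \FF_m(z)=\frac{e(m_1x_1+m_2x_2)F(m_1y_1,m_2y_2)}{m_1m_2}.
\]
Unfolding gives $\langle\phi,P_{1,1}\rangle=\langle W_\alpha,F\rangle$. From \eqref{seed}
and $\TT^*=\iota\TT\iota$ we get
\begin{equation}\label{hecke}
\begin{split}
 \TT P_{m_1,m_2}&=P_{m_1,2m_2}+P_{2m_1,m_2/2}+P_{m_1/2,m_2},\\
 \TT^*P_{m_1,m_2}&=P_{2m_1,m_2}+P_{m_1/2,2m_2}+P_{m_1,m_2/2},
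\end{split}
\end{equation}
where terms with a non-integral index are omitted.

\begin{lemma}\label{lemP}
If $\gamma\in\Gamma$ and both $z$ and $\gamma z$ have $y_1,y_2>1$, then $\gamma$ is upper
triangular. Consequently, if $F$ is supported in $(8,\infty)^2$, then
$\langle P_m,P_n\rangle=\delta_{m,n}\|F\|^2$ for $m,n\in\{1,\dots,8\}^2$.
\end{lemma}

\begin{proof}
Let $v_1,v_2,v_3$ be the rows of $z$. Since $y_1y_2>y_1>1$, the only shortest non-zero
vectors of $\ZZ^3z$ are $\pm v_3$. After projection orthogonal to $v_3$, the only
shortest ones are the images of $\pm v_2$. The same applies to the rows of $\gamma z$,
which span the same lattice. So $\gamma$ is upper triangular.

When we unfold $\langle P_m,P_n\rangle$, only the four diagonal matrices in $\Gamma$
therefore contribute. They change the signs of $x_1$ and $x_2$ in the four possible ways.
The $x$-integral vanishes unless $\gamma=1$ and $m=n$, and that term equals $\|F\|^2$.
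\end{proof}

Now let $F$ be as in \eqref{defF}. Then $P=P_{1,1}$ has norm one. Let $\mu$ be its
spectral measure.

\begin{prop}\label{proploc}
Let $0<\delta\leq1$, and let $T_1,T_2$ be sufficiently large in terms of $X$. Then
\[
 \mu\{\varpi:\|\alpha-\tau\|>\delta\}\ll(\delta X)^{-2}
\]
with an absolute implied constant.
\end{prop}

\begin{proof}
Let $k\in\{1,2,3\}$. By \eqref{toda}, $D(\tau_k)P$ is the Poincar\'e series obtained on
replacing $f$ by
\[
 \Bigl(\prod_{j}(\tau_k-\tau_j-p_j)+4\pi^2y_1^2(\tau_k-\tau_3-p_3)
 +4\pi^2y_2^2(\tau_k-\tau_1-p_1)\Bigr)f
 =\chi_\tau'(\tau_k)\bigl(-p_kf+o(1)\bigr).
\]
Here we used that both factors of $\chi_\tau'(\tau_k)=\prod_{j\neq k}(\tau_k-\tau_j)$
tend to infinity. Put $r_k(\alpha)=\chi_\alpha(\tau_k)/\chi_\tau'(\tau_k)$. By
\eqref{spec} and Lemma \ref{lemP},
\[
 \int|r_k(\alpha)|^2d\mu=\int|p_kf|^2\,\frac{dy_1\,dy_2}{y_1y_2}+o(1)\ll X^{-2}.
\]
So $|r_1|,|r_2|,|r_3|\leq\delta/4$ outside a set of measure $O((\delta X)^{-2})$.

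We finish with the standard inclusion argument for the roots of a polynomial. By partial
fractions,
\[
 \frac{\chi_\alpha(u)}{\chi_\tau(u)}=1+\sum_{k=1}^3\frac{r_k(\alpha)}{u-\tau_k}.
\]
If all $|r_k|\leq\delta/4$, the sum has modulus at most $3/4$ on the boundaries of the
three disjoint discs $|u-\tau_j|\leq\delta$. By Rouch\'e's theorem each disc contains one
root of $\chi_\alpha$. Thus $\|\alpha-\tau\|\leq\delta$.
\end{proof}

\section{Lattice points}\label{seclat}

Attach to $z$ the lattice $\Lambda=(\det z)^{-1/3}\ZZ^3z$ of covolume one. The last row
of $\gamma$ identifies $Q\backslash\Gamma$ with the pairs $\pm v$ of primitive vectors in
$\Lambda$, and $\det(\gamma z)=|v|^{-3}$. Let $\ell=\ell(z)$ be the length of a shortest
non-zero vector in the dual lattice. The dual lattice is isometric to the one attached to
$\iota(z)$, so
\begin{equation}\label{dual}
 \ell(z)^{-12}\leq E(\iota(z),4).
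\end{equation}
We also need the $Q$-invariant height
$h(z)=\max_{M\in SL_2(\ZZ)}\Im(Mz_2)\geq\sqrt3/2$. The projection of $\Lambda$ orthogonal
to $v$ has covolume $1/|v|$. If its shortest non-zero vector has length $q$, then
$h(\gamma z)=1/(|v|q^2)$.

\begin{lemma}\label{lemL}
{\rm(a)} Apart from one shortest pair, $\Lambda$ contains $O(R^2/\ell+R^3)$ primitive
vectors of length at most $R$.

{\rm(b)} The sum of $h(\gamma z)^{-1/2}$ over all $\gamma\in Q\backslash\Gamma$ with
$\det(\gamma z)\geq1$ is $O(1)$.

{\rm(c)} If $y_2\leq1$, then $\int_0^1h(z)^{1/2}dx_2\ll1$.
\end{lemma}

\begin{proof}
(a) The successive minima of $\Lambda$ satisfy $\lambda_1\lambda_2\lambda_3\asymp1$ and
$\lambda_3\asymp1/\ell$; see \cite[Chapter VIII]{Ca}. If $R<\lambda_2$, only the shortest
pair can occur. Otherwise the number of all vectors of length at most $R$ is
$\ll\prod_j(1+R/\lambda_j)\ll R^2\lambda_3+R^3$.

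(b) For $\ell\geq1$ this follows from (a). Let $\ell<1$, and let $v^*$ be a shortest dual
vector. If $|v|\leq1$, the integer $v\cdot v^*$ vanishes. So $v$ lies in the plane lattice
$\Lambda\cap(v^*)^\perp$, which has covolume $\ell$. Hence $q\leq\ell/|v|$, that is,
$h(\gamma z)^{-1/2}\leq\ell|v|^{-1/2}$. By (a), the sum is
\[
 \ll1+\sum_{R=1,\frac12,\frac14,\dots}\frac{R^2}\ell\cdot\frac\ell{R^{1/2}}\ll1.
\]

(c) If $h(z)>Y\geq1$, then $|cz_2+d|^2<y_2/Y$ for some integers $c\geq1$ and $d$. Thus
$c<(y_2Y)^{-1/2}$, and $cx_2$ is within $(y_2/Y)^{1/2}$ of an integer. Such
$x_2\in[0,1]$ form a set of measure at most $2/Y$, and the claim follows.
\end{proof}

As a result, Bessel's inequality extends from the region of Lemma \ref{lemP} to the
larger region $\det y\geq1$.

\begin{prop}\label{propB}
If $G\in L^2(d^*y)$ is supported in $\det y\geq1$, then
\[
 \sum_{\phi\in\BB}\frac{|\langle W_\alpha,G\rangle|^2}{\omega_\phi}\ll\|G\|^2.
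\]
\end{prop}

\begin{proof}
We first show that every finite linear combination $\Phi$ of cusp forms satisfies
\begin{equation}\label{bessel}
 \int_{\det y\geq1}|\Phi_{1,1}(y)|^2\,d^*y\ll\|\Phi\|^2.
\end{equation}
For $y_2\leq1$, Cauchy--Schwarz and Lemma \ref{lemL}(c) give
\[
 |\Phi_{1,1}(y)|^2\ll\int_0^1\Bigl|\sum_{m_2\neq0}\Phi_{1,m_2}(y)e(m_2x_2)\Bigr|^2
 h(z)^{-1/2}\,dx_2.
\]
By \eqref{unfold} with $g=\mathbf 1_{\det\geq1}h^{-1/2}$ and Lemma \ref{lemL}(b), the part
$y_2\leq1$ of \eqref{bessel} is $O(\|\Phi\|^2)$. On the part $y_1\leq1$ we have
$y_1y_2^2\geq y_1^2y_2\geq1$, so it is covered by the same bound for $\Phi\circ\iota$.
The part $y_1,y_2>1$ is at most $4\|\Phi\|^2$ by the first assertion of Lemma \ref{lemP}.

Now take $\Phi=\sum_\phi\overline{\langle W_\alpha,G\rangle}\,\phi/\|\phi\|^2$, summed
over any finite subset of $\BB$. By \eqref{bessel},
\[
 \sum_\phi\frac{|\langle W_\alpha,G\rangle|^2}{\|\phi\|^2}=\|\Phi\|^2
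 =\langle\Phi_{1,1},G\rangle\ll\|\Phi\|\,\|G\|.
\]
Together with \eqref{norm} this proves the proposition.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Let $\tau$ and $F$ be as in \eqref{defF}, and let $\mu$ be the spectral measure of
$P=P_{1,1}$. The window in the theorem contains the ball $\|\alpha-\tau\|\leq K$ and is
contained in the ball $\|\alpha-\tau\|\leq3K$. For large $T_0$ the latter contains no
exceptional form, because two entries of \eqref{exc} have the same imaginary part. By
\eqref{spec} and \eqref{norm},
\begin{equation}\label{atom}
 \mu(\{\phi\})\asymp|\langle W_\alpha,F\rangle|^2/\omega_\phi.
\end{equation}

\emph{Upper bound.} Take $X=3$. As $\mu$ has mass one, \eqref{atom} and Proposition
\ref{propF} give $\sum_{\|\alpha-\tau\|\leq1/6}\omega_\phi^{-1}\ll V$. The forms in the
window are covered by $O_K(1)$ such balls.

\emph{Lower bound.} Let $0<\delta\leq\min(K,1/2)$ and $X=\delta^{-2}$. Consider
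\[
 \mathcal A=H(2^{\tau_1})H(2^{\tau_2})H(2^{\tau_3}).
\]
This is a cubic polynomial in $\TT,\TT^*$, in which $\TT^3$ has coefficient $-1$. By
\eqref{hecke}, $\mathcal AP$ is a linear combination of the $P_m$ with $m_1,m_2\leq8$. To
get from $(1,1)$ to $(1,8)$ in three steps, one must double $m_2$ each time, and only
$\TT$ does this when $m_1=1$. So $P_{1,8}$ has coefficient $-1$, and Lemma \ref{lemP}
gives $\|\mathcal AP\|\geq1$.

On the spectral side, $|H_\varpi(\xi)|\leq9$ for $|\xi|=1$, and $H_\varpi'(\xi)\ll1$ for
$|\xi|\leq2$. Thus $|\mathcal A_\varpi|\leq9^3$ for all $\varpi$. If $\varpi$ is not
cuspidal and $\|\alpha-\tau\|\leq\delta$, then $\mathcal A_\varpi\ll\delta$ by Lemma
\ref{lemE}. By Proposition \ref{proploc}, the set $\|\alpha-\tau\|>\delta$ has measure
$O(\delta^2)$. Hence \eqref{spec} yields
\[
 1\leq\|\mathcal AP\|^2\leq9^6\,\mu\{\phi\in\BB:\|\alpha-\tau\|\leq\delta\}+O(\delta^2)
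\]
with an absolute implied constant, provided that $T_0$ is large in terms of $\delta$. Fix
$\delta$ so that the error term is at most $1/2$. By \eqref{atom} and Proposition
\ref{propF},
\[
 1\ll\mu\{\phi\in\BB:\|\alpha-\tau\|\leq\delta\}
 \ll_K\frac1V\sum_{\|\alpha-\tau\|\leq K}\frac1{\omega_\phi}.\qedhere
\]
\end{proof}

For the remaining theorems we need the upper bound near the walls as well. For every
$\tau$,
\begin{equation}\label{count}
 \sum_{\|\alpha-\tau\|\leq1}\omega_\phi^{-1}\ll V.
\end{equation}
If $V\geq1/\eta$, this follows from Propositions \ref{propG}(a) and \ref{propB}.
Otherwise $\tau$ is bounded, and only finitely many forms occur.

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
We may assume that $\eps\leq1/4$ and that $T$ is large. By passing to dual forms and
subdividing the range of $\kappa$, it is enough to treat $|\kappa-T|\leq1/2$. These forms
satisfy $\|\alpha-\tau\|\leq1$ for $\tau=(iT,iT,-2iT)$, where $V\asymp T^2$. By
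\eqref{count}, those with $\rho<\eps$ contribute $O(T^{2+4\eps})$ to
$\sum T^{4\rho}/\omega_\phi$. For the others, Propositions \ref{propG}(b) and \ref{propB}
give
\[
 \sum_{\rho\geq\eps}\frac{T^{4\rho-3}}{\omega_\phi}\ll_\eps\|G'\|^2\ll T^{-1}.
\]
We remove the weights by \eqref{li} and rename $\eps$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
Let $\phi$ run over the finitely many forms with $\|\alpha-\tau\|\leq1$. By duality and
\eqref{norm}, it suffices for \eqref{local} to bound
\[
 \Sigma=\sum_{m_1^2m_2\leq N}\Bigl|\sum_\phi b_\phi\frac{A_\phi(m)}{\|\phi\|}\Bigr|^2
 \qquad\text{when }\ \sum_\phi|b_\phi|^2=1.
\]
Take $G$ from Proposition \ref{propG}(a), and put
\[
 \Phi=\sum_\phi\frac{b_\phi}{\langle W_\alpha,G\rangle}\frac\phi{\|\phi\|},\qquad
 G_m(y)=\frac{G(m_1y_1,m_2y_2)}{m_1m_2},\qquad R=\Bigl(\frac N{\eta V}\Bigr)^{1/3}.
\]
Then $\|\Phi\|\ll1$, and the inner sum in $\Sigma$ equals $\langle\Phi_m,G_m\rangle$.
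Moreover $\|G_m\|^2=\|G\|^2\ll V$, and $G_m$ is supported in $\det y\geq R^{-3}$. By
Cauchy--Schwarz, \eqref{unfold} and Lemma \ref{lemL}(a),
\[
 \Sigma\ll V\sum_{m\in\NN^2}\int_{\det y\geq R^{-3}}|\Phi_m|^2\,d^*y
 \ll V\Bigl(1+R^3+R^2\int_{\Gamma\backslash\hh}|\Phi|^2\ell^{-1}\,dz\Bigr).
\]
We have $|\Phi|^2\ll\sum_\phi|\phi|^2/\omega_\phi$ pointwise. The trivial bound for Hecke
eigenvalues gives $L(\phi\times\tilde\phi,4)\ll1$. Using \eqref{dual}, then \eqref{RS}
for $\tilde\phi$ together with Lemma \ref{lemZ}, and finally \eqref{count}, we obtain
\[
 \int|\Phi|^2\ell^{-12}\,dz
 \ll\sum_\phi\frac1{\omega_\phi}\int|\tilde\phi(z)|^2E(z,4)\,dz
 \ll\sum_\phi\frac{V^3}{\omega_\phi}\ll V^4.
\]
By H\"older's inequality $\int|\Phi|^2\ell^{-1}dz\ll V^{1/3}$. Hence
$\Sigma\ll V+N+(VN)^{2/3}$, which is \eqref{local}.

The forms in \eqref{global} are covered by $O(T_1T_2)$ unit balls with
$V\ll T_1T_2(T_1+T_2)$. We have $A_\phi(n,1)=\overline{A_\phi(1,n)}$ and
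$(VN)^{2/3}=V^{2/3}(N^2)^{1/3}\leq V+N^2$. So \eqref{global} follows from \eqref{local}
with $m_1=1$ and from \eqref{li}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm4}]
Let $\|\alpha-\tau\|\leq1$, and let $L_\infty(\phi,s)$ be the gamma factor of
$L(\phi,s)=\sum_nA_\phi(1,n)n^{-s}$. The approximate functional equation
\cite[Theorem 5.3]{IK} gives
\[
 |L(\phi,1/2)|\leq\frac1\pi\Bigl|\sum_{n\geq1}\frac{A_\phi(1,n)}{n^{1/2}}
 \int_{(2)}\frac{L_\infty(\phi,\frac12+s)}{L_\infty(\phi,\frac12)}\,
 \frac{e^{s^2}}{n^s}\,\frac{ds}s\Bigr|.
\]
On any fixed line $\Re s=c>0$ the gamma quotient is $\ll_cT^{3c/2}e^{O(|s|)}$. Put
$N=T^{3/2+\eps}$. Taking $c$ large shows that the terms $n>N$ contribute $O_\eps(1)$. For
the other terms we take $c=\eps$, and Cauchy--Schwarz gives
\[
 |L(\phi,1/2)|^2\ll_\eps1+T^{3\eps}\int_\RR
 \Bigl|\sum_{n\leq N}\frac{A_\phi(1,n)}{n^{1/2+\eps+it}}\Bigr|^2e^{-t^2/2}\,dt.
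\]
Since $V\ll T^3$, we have $V+N+(VN)^{2/3}\ll T^{3+\eps}$. The first claim now follows
from \eqref{local}, \eqref{count} and \eqref{li}, after renaming $\eps$. The second
follows by summing over $O(T^2)$ balls.
\end{proof}

\end{document}
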